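\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\epsilon}
\newcommand{\bt}{\beta_\triangle}
\newcommand{\ut}{u_\triangle}
\DeclareMathOperator{\curl}{curl}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{Optimality of the triangular vortex lattice\\ in the lowest Landau level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Abrikosov conjecture in the lowest Landau level. For every period
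cell and any number of vortices per cell, the ratio
$\langle|u|^4\rangle/\langle|u|^2\rangle^2$ is at least $\bt=1.159595\ldots$,
and only the triangular lattice attains this value. It follows that Abrikosov's
formulas for the energy and the magnetisation near the upper critical field hold
for every type II superconductor, without a lattice ansatz. The proof treats the
energy as a linear functional of the autocorrelation function of the density.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the minimisation of the Abrikosov ratio
\begin{align}\label{eq:beta}
\beta[u]:=\frac{\langle|u|^4\rangle}{\langle|u|^2\rangle^2},
\qquad u(x)=h(x)\,e^{-\pi|x|^2/2},
\end{align}
where $x\in\R^2\cong\C$, the function $h$ is entire, $|u|$ is doubly periodic
and $\langle\cdot\rangle$ is the mean value. Functions of this form make up the
lowest Landau level for one flux quantum per unit area, and the zeros of $h$ are
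their vortices. The ratio \eqref{eq:beta} selects the vortex pattern of a type
II superconductor near its upper critical field \cite{Abr} and of a rapidly
rotating Bose--Einstein condensate \cite{ABN}.

\medskip

Abrikosov \cite{Abr} found the value $1.18$ for the square lattice. Kleiner,
Roth and Autler \cite{KRA} found the smaller value
\begin{align}
\bt:=\sum_{j,k\in\Z}e^{-\frac{2\pi}{\sqrt3}(j^2+jk+k^2)}=1.159595\ldots
\end{align}
for the triangular lattice. The Abrikosov conjecture asserts that no arrangement
of vortices does better. Here we prove this assertion, together with uniqueness
and a stability estimate which is uniform in the period cell.

\medskip

The starting point is an idea of Brazke, Kn\"upfer and Marciniak--Czochra
\cite{BKM}, see also Kn\"upfer and Shi \cite{KS}. They write a nonlocal
isoperimetric energy as a linear functional of the radially symmetrised
autocorrelation function, and they obtain sharp bounds from the behaviour of
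this function at the origin. We apply this to the density $|u|^2$, that is, to
\begin{align}\label{eq:c}
c_u(r):=\frac1{2\pi}\int_{\mathbb S^1}\big\langle|u(\cdot+re)|^2\,|u|^2\big\rangle\,de .
\end{align}
The energy is $c_u(0)$, and the holomorphy of $h$ imposes sign conditions on the
entire expansion of $c_u$ at the origin. The decisive fact is that the
triangular lattice turns infinitely many of these inequalities into equalities.

\paragraph{Related Literature}
For states with one vortex per cell, $\beta$ is a theta function of the lattice.
Optimality of the triangular lattice in this two--parameter family follows from
Montgomery's theorem \cite{Mon}, see \cite{NV,ABN}. The corresponding solutions
of the Ginzburg--Landau equations and their stability are studied in \cite{ST}.
Without the lattice ansatz, the energy of superconductors with large
Ginzburg--Landau parameter \cite{AS,FK} and of rotating condensates \cite{NR} is
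known to be governed by the infimum of $\beta$ over large cells. To our
knowledge, the value of this infimum had not been determined.

\medskip

The constraints in Lemma \ref{lem:expansion} are familiar in quantum Hall
physics, as the positivity of pair amplitudes and the self--duality of the
structure factor \cite{Hal1,Hal2}. They underlie the numerical bootstrap in
\cite{Gao}. Test functions with double zeros on the shells of a lattice come
from the linear programming method of Cohn and Kumar \cite{CK}, which is sharp
in dimensions $8$ and $24$ \cite{CKMRV}.

\medskip

By self--duality, a sharp Cohn--Kumar function $f$ for the planar Gaussian would
also give $\beta\ge\bt$, through the test function $f-\hat f$. We recall a 2026
announcement by OpenAI of a computer--assisted construction of such functions,
for energies of point configurations. As we remember it, the lattice shells are
covered there by residue classes and a finite block is separated from a tail. We
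use both devices and claim no credit for them. We could not consult that work,
and none of its results is used. The additional equalities mentioned above allow
us to do without an exact Cohn--Kumar function, and they also give uniqueness.

\paragraph{Structure of the paper}
Section \ref{sec:results} contains the results and the plan of the proofs. The
constraints on the autocorrelation function are derived in Section
\ref{sec:auto}, and the theorems are proved in Section \ref{sec:proofs}. The
Appendix records the inversion of one explicit $8\times8$ matrix.

\paragraph{Notation}
We write $x^\perp:=(-x_2,x_1)$, $\zeta:=e^{i\pi/3}$ and
$\alpha:=2\pi/\sqrt3=3.62759\ldots$. The magnetic translations are
$T_au(x):=e^{i\pi a^\perp\cdot x}u(x-a)$. The Laguerre polynomials and functions
are
\[
L_m(y):=\sum_{j=0}^m\binom mj\frac{(-y)^j}{j!},\qquad
\ell_m(s):=e^{-\alpha s}L_m(2\alpha s).
\]
For an integer $N\ge0$ let $I_N:=[N-\frac12,N+\frac12)\cap[0,\infty)$. All $L^p$
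norms of periodic functions are averages,
$\|f\|_p:=\langle|f|^p\rangle^{1/p}$, and $\|f\|_{p,\Omega}$ is the
corresponding average over $\Omega$.

\section{Statement and discussion of the results}\label{sec:results}

The admissible class is
\[
\cA:=\big\{u=he^{-\pi|x|^2/2}:\ h\text{ entire},\ |u|\text{ is $\Gamma$--periodic
for some lattice }\Gamma,\ \langle|u|^2\rangle=1\big\}.
\]
The lattice $\Gamma\subset\R^2$ has rank two and may depend on $u$. Let
$\Lambda$ be the triangular lattice of covolume one and let $\sigma$ be its
Weierstrass sigma function. We define $\ut$ as the positive multiple of
$\sigma e^{-\pi|x|^2/2}$ which belongs to $\cA$ (see Lemma \ref{lem:tri}).

\begin{theorem}[Optimality and uniqueness]\label{thm:main}
Every $u\in\cA$ satisfies $\beta[u]\ge\bt$. Equality holds if and only if $|u|$
agrees with $|\ut|$ up to a translation and a rotation.
\end{theorem}

The excess energy also controls the distance to the triangular lattice, with a
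constant that does not depend on the number of vortices.

\begin{corollary}[Stability]\label{cor:stab}
For every $u\in\cA$ and $r\ge0$,
\[
|c_u(r)-c_{\ut}(r)|\le 2\cdot10^9\,e^{r^2}\,\big(\beta[u]-\bt\big).
\]
\end{corollary}

Next, fix $\kappa>1/\sqrt2$. The Ginzburg--Landau energy per unit area in the
applied field $H$ is
\[
\cG_H[\psi,A]:=\Big\langle|(\nabla-iA)\psi|^2+(\curl A-H)^2
+\frac{\kappa^2}2(1-|\psi|^2)^2\Big\rangle .
\]
A smooth pair $(\psi,A)$ on $\R^2$ is admissible if its translates by some
lattice are gauge equivalent to it. Let $\cE(H)$ be the infimum of $\cG_H$ over
all admissible pairs, with cells of any size and shape. The upper critical field
is $\kappa^2$.

\begin{theorem}[Abrikosov's formulas]\label{thm:GL}
Let $\kappa>1/\sqrt2$ and $H=\kappa^2-\eps$. As $\eps\downarrow0$,
\begin{align}\label{eq:GL}
\cE(H)=\frac{\kappa^2}2-\frac{\eps^2}{(2\kappa^2-1)\bt}+o(\eps^2).
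\end{align}
Moreover, admissible pairs with $\cG_H[\psi_\eps,A_\eps]\le\cE(H)+o(\eps^2)$
satisfy
\begin{align}\label{eq:mag}
H-\langle\curl A_\eps\rangle=\frac{\eps}{(2\kappa^2-1)\bt}+o(\eps).
\end{align}
\end{theorem}

\paragraph{Strategy of the proofs}
We expand $c_u-c_{\ut}$ at the origin and collect the coefficients $a_m$ in a
power series $F$, so that $a_0=\beta[u]-\bt$. The odd coefficients vanish, and
those with $m\equiv4\pmod6$ are nonnegative. Because of this, the maximum $M$ of
$|F|$ on a circle is controlled by the values on one third of that circle.

The $a_m$ are also the Laguerre moments of a measure $\mu$ which is nonnegative
away from the shells of the triangular lattice. We estimate $\mu$ near the first
shells by means of polynomials, and everywhere else by means of a trigonometric
polynomial. This leads to $M\le2\cdot10^8\max\{a_0,0\}+0.84\,M$. Hence $a_0\le0$
forces $F=0$. Apart from values of elementary functions, the only numerical
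input is Lemma \ref{lem:poly}.

\paragraph{Relation to the full Ginzburg--Landau model}
Theorem \ref{thm:main} is exact, while Theorem \ref{thm:GL} is asymptotic. We do
not prove that Ginzburg--Landau minimisers are exactly periodic at a fixed field
$H<\kappa^2$.

\begin{remark}[States without periodicity]
Let $u=he^{-\pi|x|^2/2}$ with an arbitrary entire $h$. By Lemma \ref{lem:local},
$\|u\|_{4,\Omega}^4\ge\bt(1-Cn^{-1/8})\|u\|_{2,\Omega}^4$ on every square
$\Omega$ of large even side $n$, with a universal $C$. Thus the constant $\bt$
does not depend on boundary conditions.
\end{remark}

\section{Autocorrelation function}\label{sec:auto}

\begin{definition}[Structure factor and pair amplitudes]
Let $u\in\cA$ and
$\rho:=|u|^2=\sum_{\xi\in\Gamma^*}\hat\rho(\xi)e^{2\pi i\xi\cdot x}$. We define a
measure on $[0,\infty)$ and its moments by
\[
S_u:=\sum_{\xi\in\Gamma^*}e^{\pi|\xi|^2}|\hat\rho(\xi)|^2\,\delta_{\pi|\xi|^2/\alpha},
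\qquad
p_m[u]:=\int\ell_m\,dS_u=\sum_{\xi\in\Gamma^*}|\hat\rho(\xi)|^2L_m(2\pi|\xi|^2).
\]
\end{definition}

By Parseval's identity, $p_0[u]=c_u(0)=\beta[u]$. The next statement shows that
all moments are finite.

\begin{proposition}\label{prop:S}
For $u\in\cA$ and $\xi\in\Gamma^*$ we have
$\hat\rho(\xi)=e^{-\pi|\xi|^2/2}\langle\bar u\,T_{\xi^\perp}u\rangle$. In
particular, $S_u(\{0\})=1$ and $S_u([0,s])\le C_\Gamma(1+s)$.
\end{proposition}

\begin{proof}
The function
$h(x_1+ix_2)\overline{h(\bar x_1+i\bar x_2)}e^{-\pi(x_1^2+x_2^2)}$ is an entire,
$\Gamma$--periodic extension of $\rho$ to $\C^2$. For $x,y\in\R^2$ it satisfies
\[
\rho(x_1+iy_1,x_2+iy_2)=u(x+y^\perp)\,\overline{u(x-y^\perp)}\;e^{2\pi|y|^2-2\pi ix\cdot y}.
\]
We shift the integration in the definition of $\hat\rho(\xi)$ to $y=-\xi/2$ and
obtain
\[
\hat\rho(\xi)=e^{-\pi|\xi|^2/2}\big\langle u(x-\tfrac12\xi^\perp)\,
\overline{u(x+\tfrac12\xi^\perp)}\,e^{-i\pi\xi\cdot x}\big\rangle .
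\]
A translation gives the formula. By the Cauchy--Schwarz inequality, each $\xi$
contributes a mass of at most one to $S_u$.
\end{proof}

\begin{lemma}[Expansion at the origin]\label{lem:expansion}
Let $u\in\cA$ and write $h(x+\frac y2)h(x-\frac y2)=\sum_mh_m(x)y^m$. Then
\begin{align}\label{eq:expansion}
c_u(r)=e^{-t}\sum_{m\ge0}p_m[u]\frac{t^m}{m!},\quad t=\frac{\pi r^2}2,
\qquad\text{and}\qquad
p_m[u]=m!\Big(\frac2\pi\Big)^m\big\|h_me^{-\pi|x|^2}\big\|_{2,\Omega}^2,
\end{align}
where $\Omega$ is a period cell. In particular, $p_m[u]\ge0$ for all $m$, and
$p_m[u]=0$ for odd $m$.
\end{lemma}

\begin{proof}
We have $c_u(r)=\sum_\xi|\hat\rho(\xi)|^2J_0(2\pi r|\xi|)$. The first identity
follows from $e^tJ_0(2\sqrt{ty})=\sum_mL_m(y)t^m/m!$. The double series
converges absolutely by the Gaussian decay of $\hat\rho$. On the other hand,
\[
\rho(x+\tfrac y2)\,\rho(x-\tfrac y2)
=e^{-\pi|y|^2/2}e^{-2\pi|x|^2}\Big|\sum_mh_m(x)y^m\Big|^2 .
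\]
We average over $|y|=r$ and $x\in\Omega$ and compare coefficients, which gives
the second identity. Finally, $h(x+\frac y2)h(x-\frac y2)$ is even in $y$.
\end{proof}

\begin{lemma}[Autocorrelation function of the triangular lattice]\label{lem:tri}
The function $\ut$ is well defined, and the following holds.
\begin{enumerate}
\item[(i)] $S_{\ut}=\sum_{j,k\in\Z}\delta_{j^2+jk+k^2}$. In particular,
$\beta[\ut]=\bt$.
\item[(ii)] $p_m[\ut]=0$ whenever $m\equiv4\pmod6$.
\item[(iii)] If $u\in\cA$ and $p_4[u]=0$, then $|u|=|\ut|$ up to a translation
and a rotation.
\end{enumerate}
\end{lemma}

\begin{proof}
We use classical facts on elliptic functions \cite[Chapter XX]{WW}. For
$\gamma\in\Lambda$ one has
$\sigma(x+\gamma)=\pm\sigma(x)e^{\eta(\gamma)(x+\gamma/2)}$ with $\eta$ additive.
Since $\zeta\Lambda=\Lambda$, we have $\sigma(\zeta x)=\zeta\sigma(x)$,
$\wp(\zeta x)=\zeta^{-2}\wp(x)$ and $\eta(\zeta\gamma)=\bar\zeta\eta(\gamma)$.
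Hence $\eta(\gamma)$ is a fixed multiple of $\bar\gamma$, and Legendre's
relation gives $\eta(\gamma)=\pi\bar\gamma$. This means that
$T_\gamma(\sigma e^{-\pi|x|^2/2})=\pm\sigma e^{-\pi|x|^2/2}$. So $\ut$ is well
defined, and (i) follows from Proposition \ref{prop:S}, because $\xi\in\Lambda^*$
if and only if $\xi^\perp\in\Lambda$.

The addition formula reads
\[
\sigma(x+y)\sigma(x-y)=\sigma(x)^2\,\sigma(y)^2\wp(y)-\sigma(x)^2\wp(x)\,\sigma(y)^2 .
\]
Only powers $y^m$ with $m\equiv0\pmod 6$ occur in $\sigma(y)^2\wp(y)$, and only
those with $m\equiv2\pmod6$ occur in $\sigma(y)^2$. This proves (ii).

For (iii), note that $\Delta\log\rho=4\pi(\sum_{h(x)=0}\delta_x-1)$, with
multiplicities. Since $\rho$ is periodic, the zeros of $h$ have density one. Let
$v:=-(h'/h)'$. Away from the zeros,
\[
h(x+y)h(x-y)=h(x)^2\exp\big(-v(x)y^2-\tfrac1{12}v''(x)y^4+O(y^6)\big).
\]
If $p_4[u]=0$, then $h_4\equiv0$. Thus $v''=6v^2$, and $(v')^2=4v^3-g_3$ for a
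constant $g_3$. At a zero $x_0$ of $h$ the function $v$ has a pole, so
$v=\wp(\cdot-x_0)$ with invariants $g_2=0$ and $g_3$. The case $g_3=0$ would give
a single pole and is excluded. Lattices with $g_2=0$ are triangular. After a
translation and a rotation, the zeros of $h$ are therefore simple and form the
lattice $\Lambda$, and $\Gamma\subset\Lambda$. Then $\log(\rho/|\ut|^2)$ is
harmonic and $\Gamma$--periodic, hence constant, and the normalisation gives
$\rho=|\ut|^2$.
\end{proof}

\section{Optimality and energy asymptotics}\label{sec:proofs}

\subsection{Reformulation of the energy}

Fix $u\in\cA$ and set $\mu:=S_u-S_{\ut}$ and $a_m:=\int\ell_m\,d\mu$. Then
$a_0=\beta[u]-\bt$. Let
\[
\cN:=\{j^2+jk+k^2:j,k\in\Z\}\setminus\{0\}=\{1,3,4,7,9,12,13,16,19,21,25,\ldots\}.
\]
By Section \ref{sec:auto}, $|\mu|$ has linear growth, and
\begin{enumerate}
\item[(P1)] $\mu\ge0$ on $[0,\infty)\setminus\cN$,
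\item[(P2)] $a_m=0$ for odd $m$,
\item[(P3)] $a_m\ge0$ for $m\equiv4\pmod6$.
\end{enumerate}
The lower bound uses nothing else. By the generating function of the Laguerre
polynomials,
\begin{align}\label{eq:F}
F(z):=\sum_{m\ge0}a_mz^m=\int\phi_z\,d\mu,\qquad
\phi_z(s):=\frac{1+\omega}2\,e^{-\alpha\omega s},\quad\omega:=\frac{1+z}{1-z},
\end{align}
and $F$ is holomorphic for $|z|<1$. We put $\varrho:=1/\sqrt2$ and
\[
M:=\max_{|z|\le\varrho}|F(z)|<\infty,\qquad
M_0:=\max\big\{|F(z)|:|z|=\varrho,\ |\arg z|\le\tfrac\pi3\big\}.
\]

\begin{lemma}[Reduction to an arc]\label{lem:arc}
We have $M\le5M_0$.
\end{lemma}

\begin{proof}
Let $F_4(z):=\sum_{m\equiv4\,(6)}a_mz^m$. By (P2),
\[
3F_4(z)=F(z)+\zeta^4F(\zeta^{-1}z)+\zeta^8F(\zeta^{-2}z).
\]
The choice $z=\zeta\varrho$ gives $F_4(\varrho)=|F_4(\zeta\varrho)|\le M_0$. By
(P3), it follows that $|F_4|\le M_0$ on the whole circle $|z|=\varrho$. If
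$\arg z\in[\frac\pi3,\frac{2\pi}3]$, then $\zeta^{-1}z$ and $\zeta^{-2}z$ lie on
the arc, and the identity yields $|F(z)|\le5M_0$. Since $F$ is even, this covers
the circle.
\end{proof}

We now introduce a weight with double zeros at the first eight points of $\cN$:
\[
q(s):=\prod_{N\in\{1,3,4,7,9,12,13,16\}}\Big(1-\frac sN\Big),\qquad
w(s):=e^{-\alpha s}q(s)^2 .
\]

\begin{lemma}[Auxiliary polynomials]\label{lem:poly}
For each $m\in\{0,2,6,8,12,14\}$ there are a polynomial
$R^{(m)}(s)=\sum_{j=0}^7R_j^{(m)}s^j$ and numbers $d_k^{(m)}$ such that
\begin{align}\label{eq:poly}
wR^{(m)}-\ell_m+\sum_{k\in\{4,10,16,22\}}d_k^{(m)}\ell_k
\in\operatorname{span}\{\ell_1,\ell_3,\ldots,\ell_{23}\}.
\end{align}
For $m=0$ we omit the superscript. All $R_j$ and $d_k$ are positive, and to four
digits
\begin{align*}
(R_0,\ldots,R_7)&=(1.160,\ 4.347,\ 4.737,\ 3.156,\ 1.109,\ 0.2475,\ 0.02658,\ 0.001456),\\
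(d_4,d_{10},d_{16},d_{22})&=(1.256\cdot10^{-2},\ 2.312\cdot10^{-5},\
2.203\cdot10^{-8},\ 2.077\cdot10^{-12}).
\end{align*}
Furthermore,
\begin{align}\label{eq:ratios}
|R_j^{(m)}|\le1.6\cdot3^mR_j,\qquad|d_k^{(m)}|\le1.6\cdot3^md_k,\qquad
\int_0^\infty e^{-x}q(-x/\alpha)^2\,dx\le5.7 .
\end{align}
\end{lemma}

The proof is a finite computation and is given in the Appendix. Integrating
\eqref{eq:poly} for $m=0$ against $\mu$, we obtain the representation
\begin{align}\label{eq:rep}
\beta[u]-\bt=\int wR\,d\mu+\sum_{k\in\{4,10,16,22\}}d_ka_k .
\end{align}
By (P1) and (P3), only the region $s\ge19$ can contribute a negative amount.

\subsection{Estimates for the structure factor}

We shall use the following form of Taylor's formula twice. Let $W$ be a smooth
weight with a double zero at the integer $N\ge1$, let $\nu$ be a signed measure
for which the integrals below converge, and let $g\in C^2(\overline{I_N})$. Then
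\begin{align}\label{eq:taylor}
\int_{I_N}\frac{gW}{(s-N)^2}\,d\nu=g(N)\int\frac{W\,d\nu}{(s-N)^2}
+g'(N)\int\frac{W\,d\nu}{s-N}+\int\Theta\,W\,d\nu,
\end{align}
where $|\Theta|\le\frac12\sup|g''|$ on $I_N$ and $|\Theta|\le4|g(N)|+2|g'(N)|$
outside $I_N$.

The first estimate bounds $\mu$ on every unit interval in terms of $M$. Set
$b:=1.12$ and
\[
P(L):=190+26.2L+12.5L^2,\qquad k_1(L):=\frac{1.53\,P(L+1)}{18.4},\qquad
k_2(L):=\frac{1.53\,P(L+4.7)}{0.686}.
\]
We note that $k_1\le k_2$, that $k_i(\lambda L)\le\lambda^2k_i(L)$ for
$\lambda\ge1$, and that
\begin{align}\label{eq:k}
k_1(2.51)\le37,\quad k_2(2.51)\le2300,\quad k_1(5.77)\le79,\quad k_2(5.77)\le4100 .
\end{align}

\begin{lemma}[Bound on unit intervals]\label{lem:unit}
Let $N\ge1$ and $L\ge2.5$. Let $\varphi\in C^2(\overline{I_N},\C)$ satisfy
$|\varphi'|\le L$ and $|\varphi''|\le1$. Then
\[
\Big|\int_{I_N}e^{\varphi(s)-bs}\,d\mu\Big|\le k_i(L)\,M\,\sup_{I_N}|e^\varphi|,
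\]
where $i=1$ if $N\equiv5,\ldots,11\pmod{12}$, and $i=2$ otherwise.
\end{lemma}

\begin{proof}
Let $\nu:=e^{-bs}\mu$ and $M':=1.53M$. In \eqref{eq:F}, the condition
$|z|\le\varrho$ is equivalent to $|\omega|^2\le6\operatorname{Re}\omega-1$. This
holds for $\omega=(b-i\theta)/\alpha$ with $|\theta|\le\pi$, since
$b/\alpha=0.3087\ldots$ and $\pi/\alpha=\sqrt3/2$. For these $\omega$ we also
have $2/|1+\omega|\le1.53$. Hence
\begin{align}\label{eq:band}
\Big|\int e^{i\theta s}\,d\nu\Big|\le M'\qquad\text{for }|\theta|\le\pi .
\end{align}
With $\vartheta:=\pi(s-2)/6$, let
\[
Q(s):=1-2\cos2\vartheta+2\cos3\vartheta=(4\cos^2\vartheta-3)(2\cos\vartheta-1).
\]
The zeros of $Q$ are simple, and they are the integers congruent to
$0,1,3,4,7,9$ modulo $12$. They include $\cN$, because $j^2+jk+k^2$ is never $2$
modulo $3$ or $2$ modulo $4$. By (P1), the measure $Q^2\nu$ is nonnegative.

The function $Q$ is the Fourier transform of a measure on
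$[-\frac\pi2,\frac\pi2]$ of total variation $5$. Suppose $Q(N)=0$ and put
$Q_N:=Q/(s-N)$. From $(e^{i\theta t}-1)/t=i\int_0^\theta e^{i\theta't}d\theta'$
we see that $Q_N$ is the transform of a measure on the same interval, of total
variation at most $10\pi/6$. Thus \eqref{eq:band} gives
\begin{align}\label{eq:Qmom}
\int Q^2d\nu\le25M',\qquad\Big|\int QQ_N\,d\nu\Big|\le26.2M',\qquad
\Big|\int Q_N^2\,d\nu\Big|\le27.5M'.
\end{align}

Since $Q$ is a product of sines, $-(\log|Q|)''=\sum_{Q(N')=0}(s-N')^{-2}$. On
$I_N$ it follows that
\begin{align}\label{eq:logconc}
0\le-(\log Q_N^2)''\le2\sum_{N'\in\Z\setminus\{N\}}(s-N')^{-2}\le2(\pi^2-4)<12 .
\end{align}
So the minimum of $Q_N^2$ and the maximum of $|(\log Q_N^2)'|$ are attained at
endpoints of $I_N$. The same is true for the minimum of $Q^2$ if $Q(N)\neq0$. As
$Q(4-s)=Q(s)=Q(s+12)$, the following values suffice:
\[
\begin{array}{c|cccccc}
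s&2.5&3.5&4.5&5.5&6.5&7.5\\\hline
|Q|\ge&0.6821&0.4142&1.3178&4.1462&2.4142&2.1462\\
Q'/Q\ (\pm0.01)&-1.72&0.31&2.48&0.28&-1.79&1.52
\end{array}
\]
For $N\equiv7,9$ we find $Q_N^2\ge18.4$ and $|(\log Q_N^2)'|\le1$. For
$N\equiv0,1,3,4$ we find $Q_N^2\ge0.686$ and $|(\log Q_N^2)'|\le4.7$. Let
$\tilde L$ be $L+1$ in the first case and $L+4.7$ in the second. Then
$g:=e^\varphi/Q_N^2$ satisfies $|g'|\le\tilde L|g|$ and
$|g''|\le(\tilde L^2+13)|g|$. We apply \eqref{eq:taylor} with $W=Q^2$. Using
\eqref{eq:Qmom} and $4+2\tilde L\le\frac12(\tilde L^2+13)$, we get
\[
\Big|\int_{I_N}e^\varphi d\nu\Big|\le\big(27.5+26.2\tilde L+12.5(\tilde L^2+13)\big)M'\sup_{I_N}|g|
=P(\tilde L)M'\sup_{I_N}|g| .
\]
This is the claim when $Q(N)=0$. Otherwise, $Q^2\ge1.73$ on $I_N$ for
$N\equiv5,6,8,10,11$, and $Q^2\ge0.46$ for $N\equiv2$. The first bound in
\eqref{eq:Qmom} then gives the claim with the constants $23\le k_1(L)$ and
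$84\le k_2(L)$, respectively.
\end{proof}

Near the origin the representation \eqref{eq:rep} gives much more. We set
\[
J:=[0,18.5),\qquad\tau:=2.2\cdot10^{-9}M,\qquad E:=\max\{a_0,0\}+\tau .
\]
By (P1), the measure $w\mu$ is nonnegative on $J$.

\begin{proposition}[Bound near the first shells]\label{prop:inner}
For $N\in\{1,3,4\}$ and $i\in\{1,2\}$,
\[
\int_JwR\,d\mu\le E,\qquad\Big|\int_J\frac{w\,d\mu}{(s-N)^i}\Big|\le\frac{20E}{N^i}.
\]
\end{proposition}

\begin{proof}
For $0\le j\le7$ let $y_j:=\int_Jws^j\,d\mu\ge0$ and
$t_j:=\int_{[18.5,\infty)}ws^j\,d\mu$.

\emph{Step 1: The tails.} Let $G_j:=e^{bs}ws^j$. On $[18.5,\infty)$ the function
$\varphi=\log G_j$ is concave, with $|\varphi''|\le1$ and
\[
\varphi'=2q'/q+j/s-(\alpha-b)\in[-2.51,0.11].
\]
Moreover, $\varphi'(19.5)<0$ and $\varphi'(23.5)<-1$. The sum
$G:=\sum_jR_jG_j=e^{bs}wR$ satisfies
\[
\begin{array}{c|cccccc}
s&18.5&19.5&20.5&21.5&22.5&23.5\\\hline
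10^{12}\,G\le&8.4&7.2&4.5&2.3&0.95&0.35
\end{array}
\]
We apply Lemma \ref{lem:unit} to each $G_j$, with $k_1$ for $19\le N\le23$ and
with $k_2$ for $N\ge24$. By \eqref{eq:k},
\begin{align}\label{eq:tail}
\sum_jR_j|t_j|\le\Big(37\,(8.4e^{0.11}+7.2+4.5+2.3+0.95)
+\frac{2300\cdot0.35}{1-e^{-1}}\Big)10^{-12}M\le\tau .
\end{align}

\emph{Step 2: The low moments.} By \eqref{eq:rep}, (P3) and \eqref{eq:tail},
\[
0\le\sum_jR_jy_j+\sum_kd_ka_k\le a_0+\tau\le E ,
\]
and every term of the two sums is nonnegative. This proves the first claim. It
also gives $|a_0|\le E$, $0\le a_4\le E/d_4$ and $0\le a_{10}\le E/d_{10}$. For
$m\in\{2,6,8,12,14\}$, we obtain from \eqref{eq:poly} and \eqref{eq:ratios} that
\[
|a_m|=\Big|\sum_jR_j^{(m)}(y_j+t_j)+\sum_kd_k^{(m)}a_k\Big|\le1.6\cdot3^m(E+\tau).
\]
Altogether, $|a_m|\le3.2\cdot3^mE$ for all $m\le15$.

\emph{Step 3: Conclusion.} Write
$\tilde w:=w/(1-s/N)^i=\sum_{m\le15}\gamma_m\ell_m$. We claim that
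$\gamma_m\ge0$. By the recurrence
\begin{align}\label{eq:rec}
yL_m=(2m+1)L_m-(m+1)L_{m+1}-mL_{m-1},
\end{align}
multiplication by $1-y/(2\alpha N')$ preserves nonnegativity of the Laguerre
coefficients of a polynomial of degree $n$, provided that $2\alpha N'\ge2n+1$.
If the linear factors of $\tilde w$ are multiplied in increasing order of their
roots, then $N'\ge(n+1)/2$ at each step. The claim follows.

Since $\int_0^\infty e^{-x}L_m(-2x)\,dx=3^m$, the last bound in
\eqref{eq:ratios} yields
\[
\sum_m3^m\gamma_m=\int_0^\infty e^{-x}\frac{q(-x/\alpha)^2}{(1+x/(\alpha N))^i}\,dx\le5.7 .
\]
Hence $|\int\tilde w\,d\mu|\le3.2\cdot5.7E\le19E$. On $[18.5,\infty)$ we have
$|\tilde w|\le R_0w$, and $\log(e^{bs}|\tilde w|)$ obeys the derivative bounds of
Step 1. So this region contributes at most $\tau\le E$, and
$|\int_J\tilde w\,d\mu|\le20E$.
\end{proof}

\begin{proposition}[Bound on the arc]\label{prop:arc}
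We have $M_0\le4\cdot10^7E+0.08M$.
\end{proposition}

\begin{proof}
Let $|z|=\varrho$, $|\arg z|\le\pi/3$ and $x:=\operatorname{Re}\omega$. Then
$|\omega|^2=6x-1$, so $|1+\omega|^2=8x$ and $|1-\omega|^2=4x$. Moreover,
$x=\frac12|1-z|^{-2}=\lambda/(3-\sqrt2)$ with $1\le\lambda\le9.25$. It follows
that
\begin{align}\label{eq:phi}
\alpha|1-\omega|\le5.77\sqrt\lambda,\qquad|\alpha\omega-b|\le5.77\lambda,\qquad
|\phi_z(s)|\le1.124\,\lambda^{\frac12-2.287s}e^{-2.287s},
\end{align}
where we used $\lambda\ge1+\log\lambda$ in the last bound. The power of $\lambda$
in this bound is at most $\lambda^{-2}$ for $s\ge\frac32$, at most $1$ for
$s\ge\frac12$, and at most $3.05$ for $s\ge0$.

\emph{Step 1: The region $s\ge6.5$.} We apply Lemma \ref{lem:unit} with
$L=5.77\lambda$, using $k_1$ for $7\le N\le11$ and $k_2$ for $N\ge12$. By
\eqref{eq:k} and \eqref{eq:phi},
\[
\Big|\int_{[6.5,\infty)}\phi_z\,d\mu\Big|\le
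1.124\,\frac{79e^{-1.167\cdot6.5}+4100e^{-1.167\cdot11.5}}{1-e^{-1.167}}\,M\le0.08M .
\]

\emph{Step 2: The intervals $I_0,I_2,I_5,I_6$.} By \eqref{eq:phi},
$|\phi_z|/w\le\lambda^{\frac12-2.287s}f$, where $f:=1.124\,e^{1.341s}/q^2$. The
function $f$ is logarithmically convex between the zeros of $q$, and
\[
\begin{array}{c|ccccccc}
s&0.5&1.5&2.5&3.5&4.5&5.5&6.5\\\hline
|q|\ge&0.285&0.0717&0.0234&0.00643&0.01147&0.0240&0.0108\\
f\le&28&1700&5.9\cdot10^4&3\cdot10^6&3.6\cdot10^6&3.2\cdot10^6&5.9\cdot10^7
\end{array}
\]
The polynomial $R$ increases on $[0,\infty)$, with $R(0)\ge1$, $R(2.5)\ge165$ and
$R(4.5)\ge1500$. Hence $|\phi_z|\le10^5wR$ on these four intervals. By
Proposition \ref{prop:inner}, they contribute at most $10^5E$ in total.

\emph{Step 3: The intervals $I_1,I_3,I_4$.} For $N\in\{1,3,4\}$ let
$q_N:=q/(s-N)$ and $g:=e^{\alpha s}\phi_z/q_N^2$. We use \eqref{eq:taylor} with
$W=w$ and $\nu=\mu|_J$. Proposition \ref{prop:inner} gives
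\begin{align}\label{eq:node}
\Big|\int_{I_N}\phi_z\,d\mu\Big|\le\bigg[\Big(\frac{20}{N^2}+4\Big)|g(N)|
+\Big(\frac{20}N+2\Big)|g'(N)|+\frac{\sup_{I_N}|g''|}{2R(N-\frac12)}\bigg]E .
\end{align}
Here $g'/g=\alpha(1-\omega)-2q_N'/q_N$, and $0\le(g'/g)'\le12$ on $I_N$ as in
\eqref{eq:logconc}. In particular, $|g|$ and $|q_N'/q_N|$ are maximal at
endpoints of $I_N$. There we find $|q_N'/q_N|\le2.5$ and $|g|=|\phi_z|/(4w)$.

For $N=1$ this gives $|g|\le425$, $|g'|\le23|g|$ and $|g''|\le541|g|$. The
bracket in \eqref{eq:node} is then at most $4\cdot10^5$.

For $N=3,4$ it gives $|g|\le9\cdot10^5\lambda^{-2}$ and
$|g''|\le133\lambda^2|g|$. So the last term in the bracket is at most
$4\cdot10^5$. For the other two terms we evaluate at $N$:
\[
\begin{array}{c|cccc}
N&|q_N(N)|&|q_N'(N)/q_N(N)|\le&|g(N)|\le&|g'(N)|\le\\\hline
3&5/168&1.21&7.1\cdot10^4&6\cdot10^5\\
4&15/728&0.49&5.7\cdot10^5&3.9\cdot10^6
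\end{array}
\]
The bracket is therefore at most $6.1\cdot10^6$ for $N=3$ and at most
$3.1\cdot10^7$ for $N=4$. The contributions of Steps 2 and 3 add up to at most
$4\cdot10^7E$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:arc} and Proposition \ref{prop:arc} give
\[
M\le2\cdot10^8\big(\max\{a_0,0\}+2.2\cdot10^{-9}M\big)+0.4M
=2\cdot10^8\max\{a_0,0\}+0.84M .
\]
Since $M$ is finite, we conclude that
\begin{align}\label{eq:M}
M\le1.25\cdot10^9\max\{a_0,0\}.
\end{align}
Suppose that $\beta[u]\le\bt$, that is, $a_0\le0$. Then $M=0$, so all $a_m$
vanish. In particular, $\beta[u]=\bt$ and $p_4[u]=0$. Lemma \ref{lem:tri} (iii)
now identifies $|u|$. The converse is Lemma \ref{lem:tri} (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stab}]
Cauchy's estimate gives $|a_m|\le2^{m/2}M$. By \eqref{eq:expansion}, we obtain
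$|c_u(r)-c_{\ut}(r)|\le Me^{(\sqrt2-1)\pi r^2/2}\le Me^{r^2}$, and it remains to
insert \eqref{eq:M}.
\end{proof}

To pass to the Ginzburg--Landau model we need a local version of Theorem
\ref{thm:main}. Let
\[
\bar D_A:=(\partial_1-iA_1)+i(\partial_2-iA_2),\qquad A_0:=\pi x^\perp .
\]
The operator $\bar D_{A_0}=2\partial_{\bar x}+\pi x$ commutes with every $T_a$.
Its kernel consists of the functions $he^{-\pi|x|^2/2}$ with $h$ entire.

\begin{lemma}[Local inequality]\label{lem:local}
Let $\Omega$ be an open square of even integer side $n\ge16$. For all smooth $u$
and $A$ on $\R^2$,
\[
\bt^{1/4}\|u\|_{2,\Omega}\le\Big(1+Cn^{-1/8}+C_n\min\big\{1,\|\curl A-2\pi\|_{2,\Omega}\big\}\Big)
\|u\|_{4,\Omega}+C_n\|\bar D_Au\|_{2,\Omega},
\]
where $C$ is universal and $C_n$ depends only on $n$.
\end{lemma}

\begin{proof}
We may assume that $\Omega$ is parallel to the axes. If the minimum equals one,
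the claim follows from H\"older's inequality. Otherwise let $a$ be the rotated
gradient of the Newton potential of $(\curl A-2\pi)1_\Omega$. Then
$\curl a=\curl A-2\pi$ in $\Omega$, and
$\|a\|_{4,\Omega}\le C_n\|\curl A-2\pi\|_{2,\Omega}$ by Young's inequality. After
a gauge transformation, $A=A_0+a$ in $\Omega$.

Choose $\chi\in C_c^\infty(\Omega,[0,1])$ with $\chi=1$ at distance at least
$\sqrt n$ from $\partial\Omega$ and with $|\nabla\chi|\le Cn^{-1/2}$. Since $n$ is
even, $T_\gamma T_{\gamma'}=T_{\gamma+\gamma'}$ for $\gamma,\gamma'\in n\Z^2$.
Hence $V:=\sum_{\gamma\in n\Z^2}T_\gamma(\chi u)$ and $f:=\bar D_{A_0}V$ are
invariant under these $T_\gamma$. In $\Omega$ we have
\[
|f|\le|\nabla\chi||u|+\big(|\bar D_Au|+|a||u|\big).
\]
The function $K(x):=e^{-\pi|x|^2/2}/(2\pi x)$ solves $\bar D_{A_0}K=\delta_0$.
Therefore $Z:=\int f(y)\,T_yK\,dy$ solves $\bar D_{A_0}Z=f$. It is invariant under
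the same $T_\gamma$ and satisfies $|Z|\le|K|*|f|$. Now $K\in L^1(\R^2)$, and the
periodisation of $|K|$ belongs to $L^{4/3}(\Omega)$. Young's inequality on the
torus gives
\[
\|Z\|_{4,\Omega}\le Cn^{-1/2}\|u\|_{4,\Omega}
+C_n\big(\|\bar D_Au\|_{2,\Omega}+\|a\|_{4,\Omega}\|u\|_{4,\Omega}\big).
\]
The difference $V-Z$ is a multiple of an element of $\cA$. Theorem
\ref{thm:main} and the triangle inequality yield
$\bt^{1/4}\|\chi u\|_{2,\Omega}\le\|u\|_{4,\Omega}+3\|Z\|_{4,\Omega}$. Finally,
$\|(1-\chi)u\|_{2,\Omega}\le Cn^{-1/8}\|u\|_{4,\Omega}$ by H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GL}]
Constants may now depend on $\kappa$. Let $B:=\curl A$ and
$\kappa_*:=(2\kappa^2-1)/4>0$. We use the Bogomolny identity
\[
|(\nabla-iA)\psi|^2=|\bar D_A\psi|^2+B|\psi|^2+\curl\operatorname{Im}\big(\bar\psi(\nabla-iA)\psi\big).
\]
The last term has mean zero, so that
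\begin{align}\label{eq:bog}
\cG_H[\psi,A]-\frac{\kappa^2}2=\|\bar D_A\psi\|_2^2+\big\|B-H+\tfrac12|\psi|^2\big\|_2^2
+\kappa_*\|\psi\|_4^4-\eps\|\psi\|_2^2 .
\end{align}

For the upper bound let $t:=\eps/(2\kappa_*\bt)$, $B_0:=H-t/2$ and
$\psi(x):=\sqrt t\,\ut(\sqrt{B_0/2\pi}\,x)$. Let $A:=\frac12B_0x^\perp+a$, where
$a$ is periodic with $\curl a=\frac12(t-|\psi|^2)$ and $\sup|a|\le Ct$. This pair
is admissible. The first term on the right of \eqref{eq:bog} is $O(t^3)$ and the
second vanishes. The remaining two add up to $-\eps^2/(4\kappa_*\bt)$.

For the lower bound it suffices to consider pairs with $\cG_H\le\kappa^2/2$. Since
$\|\psi\|_2\le\|\psi\|_4$, we get from \eqref{eq:bog} that
\[
\|\psi\|_4^2+\|\bar D_A\psi\|_2+\|B-H\|_2\le C\eps .
\]
With $l:=\sqrt{2\pi/H}$, let $u(x):=\eps^{-1/2}\psi(lx)$ and
$\tilde A(x):=lA(lx)$. Then
\[
\|u\|_4\le C,\qquad\|\bar D_{\tilde A}u\|_2\le C\eps^{1/2},\qquad
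\|\curl\tilde A-2\pi\|_2\le C\eps .
\]
We apply Lemma \ref{lem:local} to all translates of $\Omega$ and take the root
mean square over the translations. As a function of the translation, the minimum
in the lemma has $L^4$ average at most $\|\curl\tilde A-2\pi\|_2^{1/2}$. Hence
\[
\bt^{1/4}\|u\|_2\le\|u\|_4+Cn^{-1/8}+C_n\eps^{1/2}.
\]
Letting first $\eps\to0$ and then $n\to\infty$, we obtain
$\|u\|_4^4\ge\bt\|u\|_2^4-o(1)$, uniformly over the pairs considered. By
\eqref{eq:bog},
\[
\cG_H-\frac{\kappa^2}2\ge\eps^2\big(\kappa_*\bt\|u\|_2^4-\|u\|_2^2-o(1)\big)
\ge-\frac{\eps^2}{4\kappa_*\bt}-o(\eps^2).
\]
This proves \eqref{eq:GL}.

Finally, put $c:=1/(4\kappa_*\bt)$ and
$m_\eps:=(H-\langle\curl A_\eps\rangle)/\eps$. For fixed $0<|\delta|<1$ we have
\[
\cE(H+\delta\eps)\le\cG_{H+\delta\eps}[\psi_\eps,A_\eps]
=\cG_H[\psi_\eps,A_\eps]+\eps^2(2\delta m_\eps+\delta^2).
\]
With \eqref{eq:GL} this gives $2\delta(m_\eps-c)\ge-(1+c)\delta^2-o(1)$. We use
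both signs of $\delta$ and let $\delta\to0$, which proves \eqref{eq:mag}.
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:poly}]
Put $y=2\alpha s$ and define $U_{mj}$ by $y^jq^2=\sum_mU_{mj}L_m(y)$ for
$0\le j\le7$. Starting from $L_0$, sixteen applications of \eqref{eq:rec} give
the column $j=0$, and each further application gives the next column. The
computation was carried out in ordinary decimal arithmetic with about ten
significant digits, whereas Section \ref{sec:proofs} needs the results to three.
The even rows are as follows, with $x(k)$ standing for $x\cdot10^{-k}$.
{\scriptsize
\[
\setlength{\arraycolsep}{3pt}
\begin{array}{r|rrrrrrrr}
m\backslash j&0&1&2&3&4&5&6&7\\\hline
0&6.2437(1)&3.8067(1)&4.5209(1)&7.8248(1)&1.7527&4.7773&15.414&59.228\\
2&8.9064(2)&-1.3226(1)&-2.3654(1)&-3.3422(1)&-9.4951(2)&3.5637&38.386&377.40\\
4&9.3103(3)&-4.9626(2)&3.7561(2)&2.9557(1)&1.1853&5.8930&48.498&564.12\\
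6&6.7535(4)&-8.1046(3)&4.3064(2)&4.6587(2)&-3.3994(1)&-3.6855&-33.571&-346.00\\
8&3.2351(5)&-7.5377(4)&1.0012(2)&-4.7458(2)&-2.3896(1)&-9.8010(2)&10.167&167.57\\
10&9.4609(7)&-4.0791(5)&1.1078(3)&-1.6090(2)&5.5972(2)&8.4236(1)&4.0062&-16.804\\
12&1.4741(8)&-1.2011(6)&6.3318(5)&-2.0252(3)&3.2145(2)&-4.3510(2)&-3.0186&-30.539\\
14&9.2727(11)&-1.6235(8)&1.7399(6)&-1.1522(4)&4.4336(3)&-7.8049(2)&-1.3794(1)&11.978\\
16&9.9701(14)&-6.5222(11)&1.8033(8)&-2.7110(6)&2.3539(4)&-1.1280(2)&2.2843(1)&1.3115\\
18&0&0&3.0508(11)&-1.7761(8)&4.2206(6)&-5.1481(4)&3.2368(2)&-8.0405(1)\\
20&0&0&0&0&1.1593(8)&-5.8218(6)&1.1293(3)&-1.0085(1)\\
22&0&0&0&0&0&0&5.3561(6)&-2.2184(3)
\end{array}
\]}%
Write $R^{(m)}=\sum_jv_jy^j$. Then \eqref{eq:poly} is the $8\times8$ system
\[
\sum_jU_{kj}v_j=\delta_{km}\qquad\text{for }k\in\{0,2,6,8,12,14,18,20\},
\]
and $d_k^{(m)}=-\sum_jU_{kj}v_j$ for $k\in\{4,10,16,22\}$. Gaussian elimination on
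the rows $2,6,8,12,14,18,20$, in this order, has the pivots
\[
8.906(2),\quad-7.102(3),\quad5.640(3),\quad-1.516(3),\quad2.232(3),\quad-3.855(4),\quad6.739(4).
\]
The kernel of these seven rows is spanned by
\[
\big(8.4266\cdot10^8,\ 4.3538\cdot10^8,\ 6.5400\cdot10^7,\ 6.0051\cdot10^6,\
2.9090\cdot10^5,\ 8947.0,\ 132.44,\ 1\big).
\]
On this vector, the rows $0,4,10,16,22$ take the values
\[
7.2669\cdot10^8,\quad-9.1247\cdot10^6,\quad-1.6799\cdot10^4,\quad-16.008,\quad-1.5090\cdot10^{-3}.
\]
So the system is invertible. Dividing by the first of these values and using
$R_j=(2\alpha)^jv_j$, we obtain the stated $R_j$ and $d_k$. For the other right
hand sides, substitution gives the following values of $R_j^{(m)}/(3^mR_j)$ and
$d_k^{(m)}/(3^md_k)$, up to $\pm0.01$.
{\scriptsize
\[
\setlength{\arraycolsep}{4pt}
\begin{array}{r|rrrrrrrr|rrrr}
m&j=0&1&2&3&4&5&6&7&k=4&10&16&22\\\hline
2&0.29&-0.73&-0.93&-1.01&-1.04&-1.05&-1.05&-1.05&-1.50&-1.09&-1.06&-1.05\\
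6&0.01&-0.07&0.24&0.49&0.59&0.63&0.64&0.65&-0.37&0.86&0.68&0.65\\
8&0.00&0.01&0.01&-0.27&-0.40&-0.46&-0.48&-0.48&0.08&-0.99&-0.53&-0.49\\
12&0.00&0.00&0.01&-0.01&0.15&0.29&0.34&0.35&-0.01&-0.41&0.52&0.36\\
14&0.00&0.00&0.00&0.00&-0.03&-0.27&-0.35&-0.38&0.01&0.16&-0.87&-0.40
\end{array}
\]}%
All entries have modulus below $1.6$. Finally, the integral in
\eqref{eq:ratios} equals $\sum_{m=0}^{16}3^mU_{m0}=5.614\ldots$.
\end{proof}

There is an independent check of this computation. Integrating \eqref{eq:poly}
against $S_{\ut}$ shows that $R^{(m)}(0)=p_m[\ut]$, up to the negligible
contribution of the shells $N\ge19$. For $m=0,2,6,8,12,14$, the linear system and
the lattice sum both give $1.1595953$, $3.065689$, $4.2855$, $1.619$, $2.47$ and
$5.2$.

\end{document}
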